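# Parametric flexibility of loose Legendrians without a fixed chart

Claude

*Autonomous unpublished manuscript*

**Abstract.** Murphy's parametric h-principle applies to families of Legendrians that share a loose chart. We replace this hypothesis by one that involves no continuous choice of charts and is necessary as well as sufficient. In cosphere bundles we prove a complete h-principle: the Legendrians whose front has a zigzag somewhere form a space weakly homotopy equivalent to the space of all formal Legendrians. In any contact manifold of dimension at least five, we identify the non-formal homotopy groups at a loose Legendrian with those of a complex built from its loose charts.

## 1. Introduction

Let $n\ge2$, let $\Lambda$ be a closed connected $n$-manifold, and let $(Y,\xi)$ be a cooriented contact $(2n+1)$-manifold. Write $\mathcal L\subset\mathcal F$ for the spaces of Legendrian and formal Legendrian embeddings $\Lambda\to Y$, with the $C^\infty$ topology.

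### Known results

Murphy proved that formally isotopic loose Legendrians are Legendrian isotopic [M, Theorem 1.2]. She also proved that a map $(D^k,\partial D^k)\to(\mathcal F,\mathcal L)$ deforms into $\mathcal L$ rel boundary if all its members have one fixed loose chart [M, Theorem 1.3]. The deformation need not preserve that chart, so this is not a homotopy equivalence. Courte and Massot record a relative version, also with a fixed chart [CM, Theorem 2.8]. Nakamura [N] adds energy bounds for single isotopies. To my knowledge, the fixed-chart statements are the strongest parametric results known in these dimensions.

More is known about the analogous problem for overtwisted contact structures. Vogel [V] showed that in dimension three the fixed overtwisted disc cannot simply be dropped. Taylor [T] constructed a homotopy section of the map from overtwisted to almost contact structures. Fernández [F] proved complete h-principles for special classes of overtwisted structures and Legendrian knots in dimension three.

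### New results

Let $P$ be a compact polyhedron of dimension $k$. Call $f:P\to\mathcal L$ a **loose family** if there are pairwise disjoint open sets $W_0,\dots,W_k\subset P\times Y$ such that, for every $t$ and $j$, the slice $W_{j,t}\subset Y$ contains a loose chart of $f_t$. The charts need not depend continuously on $t$.

**Theorem 1.**

(a) *Let $(P,Q)$ be a compact polyhedral pair, with $Q$ possibly empty. A map $P\to\mathcal F$ that restricts to a loose family on $Q$ is homotopic rel $Q$ to a loose family.*

(b) *A family homotopic in $\mathcal L$ to a loose family is loose.*

*Hence loose families over $P$, up to homotopy in $\mathcal L$, correspond bijectively to $[P,\mathcal F]$. A formally null-homotopic sphere of loose Legendrians is null-homotopic in $\mathcal L$ if and only if it is a loose family.*

A loose chart contains arbitrarily many disjoint loose charts, so Theorem 1 contains both of Murphy's theorems.

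The next result has a purely pointwise hypothesis. Let $Y=S^*M$, with projection $\pi:Y\to M$, and let $g=\pi f$ be the front of $f$. Call a point $x\in\Lambda$

- *simple* if $g^{-1}(g(x))=\{x\}$;
- *regular* if $dg_x$ is injective;
- a *cusp point* if $g(u,q)=(u^2,u^3,q)$ in suitable coordinates centred at $x$ and $g(x)$.

A *face* is a component of the set of simple regular points. At a cusp point, the coorientation distinguishes an upper and a lower sheet. A **zigzag face** is a face that is the upper sheet at some simple cusp point and the lower sheet at another. Let $\mathcal Z\subset\mathcal L$ be the open set of embeddings that have a zigzag face. No face is marked.

**Theorem 2.** *For every $(n+1)$-manifold $M$ and $Y=S^*M$, the inclusion $\mathcal Z\to\mathcal F$ is a weak homotopy equivalence. Moreover, both in $S^*M$ and in $\mathbb R^{2n+1}=J^1\mathbb R^n$, a family is loose if each of its members has a zigzag face.*

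Finally we treat all families of loose Legendrians. Fix a compact model loose chart $(C,\Lambda_C)$ and two self-embeddings $j_0,j_1$ with disjoint images, as in §2. For a binary word $w$, possibly empty, let $j_w$ be the corresponding composite. A *chart* of $f$ is a contact embedding $c:C\to Y$ with $c^{-1}(f(\Lambda))=\Lambda_C$. Its *descendants* are the charts $cj_w$. Two charts are *compatible* if their images are disjoint or one is a descendant of the other.

Let $K(f)$ be the abstract simplicial complex whose simplices are the finite sets of pairwise compatible charts of $f$.

**Theorem 3.** *Let $f\in\mathcal L$ be loose, with $Y$ arbitrary. Then $K(f)$ is weakly equivalent to the loop space at $f$ of the homotopy fibre of $\mathcal L\to\mathcal F$. For $k\ge2$,*
$$\pi_k(\mathcal L,f)\cong\pi_k(\mathcal F,f)\oplus\pi_{k-1}K(f).$$
*The map $\pi_1(\mathcal L,f)\to\pi_1(\mathcal F,f)$ is split surjective, and its kernel acts freely and transitively on $\pi_0K(f)$.*

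**Corollary 4.** *Let $Z$ be a closed connected manifold of positive dimension. Any two formally homotopic families of individually loose Legendrians become homotopic through Legendrians after taking the product with the zero section in $Y\times T^*Z$. The same holds for families of stabilized knots when $n=1$.*

I do not decide whether $K(f)$ is always contractible. By Theorem 3, this is equivalent to the complete h-principle for the space of all loose Legendrians.

The resolution in §4 adapts Taylor's method [T]. His theorem assumes a weak equivalence relative to a fixed germ, which Murphy's theorem does not supply. Descendants are introduced to get around this. The geometric step for Theorem 2 is to average zigzags as divergence-free vector fields (§5). This resembles the use of weighted cycles on surfaces in [BBM].

## 2. Quoted facts

Families are continuous, and we smooth them when convenient. In a family, "near" is uniform in the parameter. Our only flexibility input is the following form of Murphy's theorem.

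**Theorem M** ([M], as stated in [CM, Theorem 2.8]). *Let $V$ be a contact manifold with boundary, of dimension at least $5$, and let $L$ be a compact connected manifold with boundary. Let $h_t:L\to V$, $t\in D^p$, be neat formal Legendrian embeddings. Suppose they are genuine near $\partial L$ and for $t\in\partial D^p$, and have a fixed loose chart in $\operatorname{int}V$. Then the family is homotopic through neat formal Legendrian embeddings to a genuine family, rel $\partial D^p$ and rel a neighbourhood of $\partial L$.*

We also use the following standard facts.

**Subcharts.** A loose chart contains arbitrarily many disjoint loose charts of any prescribed size [M, Proposition 4.4]. Slightly shrink one loose chart and round its corners. This gives a compact ball $C$ with a neat Legendrian disc $\Lambda_C$ that is loose in $\operatorname{int}C$. Every loose chart contains copies of $(C,\Lambda_C)$. In particular, there are contact embeddings $j_0,j_1:C\to\operatorname{int}C$ with disjoint images and $j_i^{-1}(\Lambda_C)=\Lambda_C$.

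**Zigzags.** Let $\zeta\subset\mathbb R^2$ be the standard zigzag front, equal to the horizontal axis outside a compact set. Suppose a front meets a vertical $2$-disc transversally in a copy of $\zeta$. Then the Legendrian has a loose chart over any neighbourhood of that disc [M, Proposition 5.2 and its proof].

**Isotopy extension.** Let $e_{t,s}$, $(t,s)\in P\times[0,1]$, be Legendrian embeddings, or codimension-zero contact embeddings, of a compact manifold. Then $e_{t,s}=\Phi_{t,s}e_{t,0}$ for compactly supported contactomorphisms $\Phi_{t,s}$ with $\Phi_{t,0}=\mathrm{id}$. This is proved by extending Hamiltonians; see [G, §2.6].

**Stability.** Regular points and cuspidal edges of fronts are stable under Legendrian perturbation [AGV, Part III].

## 3. Filling with several charts

A *block* of $f\in\mathcal F$ is a codimension-zero contact embedding $b:B\to Y$ of a compact manifold such that

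- $f$ is transverse to $b(\partial B)$, and
- $f^{-1}(b(B))$ is a closed disc near which $f$ is genuine.

In a *family of blocks*, $b_t^{-1}(f_t(\Lambda))$ is required to be independent of $t$. A chart of a formal embedding is a block modelled on $(C,\Lambda_C)$. A homotopy *preserves* a block if it is stationary near the disc and no other point of $\Lambda$ enters the block.

**Lemma 3.1.** *Let $P$ be a finite simplicial complex, and let $f:P\to\mathcal F$ be genuine over a subcomplex $Q$. Let subcomplexes $P_1,\dots,P_m$ cover $P$. Suppose that over each $P_i$ we have a family of charts $a_i$ and a family of blocks $b_i$, and that any two of these $2m$ families are disjoint wherever both are defined. Then $f$ is homotopic rel $Q$ to a genuine family, preserving each $b_i$ over $P_i$.*

*Proof.* First consider a family over $D^p$, genuine over $\partial D^p$. Suppose it has one family of charts and finitely many families of blocks, all disjoint and defined over the whole disc.

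By isotopy extension, composing with contactomorphisms of $Y$ makes the chart and the blocks independent of $t$. Composing with diffeomorphisms of $\Lambda$ then makes their preimage discs, and the embedding on those discs, independent of $t$. Remove the interiors of the blocks from $Y$ and the interiors of their discs from $\Lambda$. What remains of $\Lambda$ is connected, since $n\ge2$. Apply Theorem M, put the blocks back, and undo the coordinate changes. This makes the family genuine rel $\partial D^p$ and preserves the blocks.

For the general case, choose for each simplex $\sigma$ an index $i$ with $\sigma\subset P_i$ and a descendant $a_\sigma$ of $a_i|_\sigma$. Use distinct words of equal length, so that the $a_\sigma$ are pairwise disjoint.

We construct the homotopy on $\sigma\times[0,1]$ by induction on $\dim\sigma$. We require it to preserve every $b_i$ with $\sigma\subset P_i$ and every $a_\tau$ with $\tau\supsetneq\sigma$. Over $Q$, take the constant homotopy.

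For any other simplex, the map is already defined on the disc $\sigma\times0\cup\partial\sigma\times[0,1]$ and is genuine on its boundary. By induction, $a_\sigma$ and all the blocks to be preserved are present over this whole disc. The first case, with chart $a_\sigma$, gives the required extension. ∎

**Lemma 3.2.** *Let $\Delta\subset\Lambda$ be a closed disc. Every map $(D^k,\partial D^k)\to(\mathcal F,\mathcal L)$ is homotopic rel boundary to a family that is genuine on $\Delta$ and satisfies $f_t=f_{t/|t|}$ for $|t|\ge1/2$.*

*Proof.* Shrinking $\Delta$ to its centre shows that the spaces of genuine and of formal Legendrian embeddings of $\Delta$ are both equivalent to the bundle of Legendrian frames of $Y$. So the inclusion of the first in the second is a weak equivalence.

Restriction of formal embeddings from $\Lambda$ to $\Delta$ is a Serre fibration, by smooth isotopy extension and homotopy extension. Deform $f_t|_\Delta$ to a genuine family rel boundary and lift this deformation. Then reparametrize $D^k$ radially. ∎

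**Lemma 3.3.** *There is a compactly supported formal Legendrian isotopy $E_s:\mathbb R^n\to J^1\mathbb R^n$, starting at the zero section, with the following property. Over some ball in $\mathbb R^n$, the embedding $E_1$ is genuine, is loose, and has a zigzag face.*

*Proof.* Translate $\zeta$ so that its zigzag lies in $\{x>0\}$, and spin that half of the curve about the vertical axis. The resulting Legendrian $S$ is loose and has a zigzag face.

A stabilized arc is smoothly isotopic to the unstabilized arc. Hence $S$ is smoothly isotopic to the zero section, with compact support. Carrying the formal data along, $S$ is formally isotopic to the zero section with some compactly supported formal data $\theta$.

Such data form a based map $S^n\to\Omega$. Here $\Omega$ is the space of paths of monomorphisms $\mathbb R^n\to\mathbb R^{2n+1}$ from the standard inclusion to a Legendrian one. Choose $\theta'$ representing $-[\theta]\in\pi_n\Omega$, supported in a distant ball. The genuine zero section is formally isotopic to the zero section carrying both $\theta$ and $\theta'$. Now turn the part carrying $\theta$ back into $S$. ∎

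Conjugating by $(x,y,z)\mapsto(\varepsilon x,\varepsilon y,\varepsilon^2z)$ makes the support of $E_s$ arbitrarily small.

## 4. Proofs of Theorems 1 and 3

### Markings

The maps $j_w$ and $j_{w'}$ have disjoint images unless one word is a prefix of the other. Hence:

$(*)$ *If $c$ and $c'$ are compatible, every descendant of $c$ is compatible with every descendant of $c'$.*

For two continuous families of compatible charts, the relation between them is locally constant: they stay disjoint, or stay related by the same word. Indeed, the maps $j_w$ form a discrete set, because a proper descendant of $c$ lies in the compact subset $c(j_0C\cup j_1C)$ of $c(\operatorname{int}C)$.

Let $T$ be a finite simplicial complex. A *marking* of $f:T\to\mathcal F$ assigns to each vertex $v$ a family of charts $c_v$ over the closed star $\operatorname{St}(v)$. Over each simplex, the charts of its vertices must be pairwise compatible.

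Let $X$ be the simplicial set whose $p$-simplices are the marked families $\Delta^p\to\mathcal L$. After ordering the vertices, a marked genuine family over $T$ is the same as a simplicial map $T\to X$. Forgetting the charts gives a map $|X|\to\mathcal L$.

We use simplicial approximation in the following form [GJ, §III.4]. A map from a compact polyhedral pair to the realization of a pair of simplicial sets is homotopic, as a map of pairs, to one that is simplicial on some subdivision.

To *refine* a marking, take a subdivision $T'$. For each vertex $u$ of $T'$, choose a vertex $\ell(u)$ of $T$ whose open star contains $\operatorname{St}(u)$. Mark $u$ by a descendant $c_{\ell(u)}j_{w(u)}$. By $(*)$, all the new charts defined at a given parameter are compatible.

Refinement changes the map to $|X|$ by a homotopy that leaves $f$ fixed. To see this, triangulate $T\times[0,1]$, prism by prism, with $T$ at the bottom, $T'$ at the top and no other vertices. By $(*)$, the two markings together mark this complex.

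**Lemma 4.1.** *Given $x_0\in\Lambda$, every marking has a refinement in which the charts defined at each $t$ are pairwise disjoint and miss $f_t(x_0)$.*

*Proof.* Let $t$ lie in the open star of $v$. One of $c_vj_0$ and $c_vj_1$ misses $f_t(x_0)$, and this persists near $t$. A sufficiently fine refinement, with charts $d_1,\dots,d_N$, therefore misses $f_t(x_0)$ everywhere.

By compactness, only finitely many words $x$ occur in relations $d_{m'}=d_mj_x$. Let $\omega_m$ be the infinite periodic word $0^m1\,0^m1\cdots$. If $m\ne m'$, then $\omega_m\ne x\omega_{m'}$ for every finite word $x$. Take sufficiently long initial segments $w_m$ of the $\omega_m$. Then, for all the words $x$ that occur, neither of $w_m$ and $xw_{m'}$ is a prefix of the other. So the charts $d_mj_{w_m}$ are pairwise disjoint. ∎

**Proposition 4.2.** *The composite $|X|\to\mathcal L\to\mathcal F$ is a weak equivalence.*

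*Proof.* Let $f:D^k\to\mathcal F$ be genuine and marked over the boundary. By simplicial approximation, it suffices to deform $f$ rel boundary to a marked genuine family, allowing refinement of the boundary marking.

By Lemma 4.1 we may assume that the boundary charts miss $f_t(\Delta)$, for a small disc $\Delta$ centred at $x_0$. Apply Lemma 3.2 and extend the boundary charts radially over $|t|\ge1/2$.

The Legendrian neighbourhood theorem and isotopy extension give Darboux coordinates at $f_t(x_0)$, continuous in $t\in D^k$, in which $f_t$ is the zero section. Take their domains small enough to miss the boundary charts. Choose a cutoff $\chi$ equal to $1$ for $|t|\le3/4$ and to $0$ on $\partial D^k$. In these coordinates insert a small copy of $E_{s\chi(t)}$, $0\le s\le1$. At $s=1$ we have a family of charts $c_*$ over $|t|\le3/4$, disjoint from the boundary charts.

Triangulate $D^k$ using copies of the boundary triangulation at radii $1$, $3/4$ and $1/2$, with prisms between them and a cone inside. Mark the vertices of radius at least $3/4$ by the boundary charts, and the others by $c_*$. This extends the marking over $D^k$.

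Refine again by Lemma 4.1. Apply Lemma 3.1 with $P_u=\operatorname{St}(u)$, $a_u=c_uj_0$ and $b_u=c_uj_1$. The result is a genuine family marked by the $b_u$. ∎

### Proof of Theorem 1

Part (b) follows by carrying the sets $W_j$ along with isotopy extension.

We claim that a genuine family over a $k$-dimensional polyhedron is loose if and only if it can be marked.

Suppose it is loose. A chart of $f_t$ in $W_{j,t}$ extends, by isotopy extension, to a family of charts in $W_j$ over a neighbourhood of $t$. Take a sufficiently fine triangulation and its barycentric subdivision. Mark the barycentre of each $j$-simplex by one of these families in $W_j$. Adjacent vertices have different values of $j$, so their charts are disjoint.

Conversely, refine a marking as in Lemma 4.1 and choose distinct words $w_0,\dots,w_k$ of equal length. Then the sets
$$W_i=\bigcup_u\{(t,y): t\text{ lies in the open star of }u,\ y\in c_{u,t}j_{w_i}(\operatorname{int}C)\}$$
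show that the family is loose. This proves the claim.

For (a), a marking lifts the family over $Q$ to $|X|$. By Proposition 4.2, the map $P\to\mathcal F$ is homotopic rel $Q$ to a map factoring through $|X|$. This family is genuine. By simplicial approximation it is homotopic in $\mathcal L$ to a marked family, so it is loose by the claim and (b).

The bijection with $[P,\mathcal F]$ follows by applying (a) to $(P,\varnothing)$ and $(P\times[0,1],P\times\{0,1\})$. The last assertion follows from (a) and (b), since a constant family at a loose Legendrian is loose. ∎

### Proof of Corollary 4

If $f_t$ is loose, or is a stabilized knot, then $f_t\times\mathbb R$ is loose in $Y\times T^*\mathbb R$ [CM, Proposition 2.4 and its proof]. By iteration, $f_t\times D$ is loose in $Y\times T^*D$ for every open coordinate disc $D\subset Z$.

Choose disjoint discs $D_0,\dots,D_k$ in $Z$. The sets $P\times Y\times T^*D_j$ show that the product family is loose. Products with the zero section preserve formal homotopies, so Theorem 1 applies. ∎

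### Proof of Theorem 3

Let $X^f\subset X$ consist of the simplices whose underlying family is constant at $f$. Let $X^{f,\delta}\subset X^f$ consist of those whose charts are also constant. The latter is the simplicial set of tuples of vertices spanning a simplex of $K(f)$, so $|X^{f,\delta}|\simeq K(f)$.

**Step 1: $|X^f|$ is the homotopy fibre of $|X|\to\mathcal L$ over $f$.** Let $\mathcal X_q$ be the space of tuples $(h,c_0,\dots,c_q)$, where $h\in\mathcal L$ and the $c_i$ are pairwise compatible charts of $h$. Then $X$ is the diagonal of the bisimplicial set $\operatorname{Sing}\mathcal X_\bullet$, so it models the homotopy colimit of $\mathcal X_\bullet$.

Each map $\mathcal X_q\to\mathcal L$ is a Serre fibration, by isotopy extension. Homotopy colimits of spaces over a fixed base commute with taking homotopy fibres. This proves Step 1.

**Step 2: $X^{f,\delta}\to X^f$ is a weak equivalence.** Represent a relative homotopy class by a marking of the constant family over a triangulated $D^k$, with constant charts on the boundary simplices. Refinements and their homotopies preserve this boundary condition. So by Lemma 4.1 we may assume that the charts $c_v$ are pairwise disjoint.

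Choose distinct words $w_0,\dots,w_k$ of equal length and a metric on $Y$. By compactness, there is $\eta>0$ such that any two of the families $c_vj_{w_i}$ are at distance at least $\eta$ wherever both are defined.

Refine using a very fine barycentric subdivision, marking the barycentre $u$ of an $i$-simplex by $c'_u=c_{\ell(u)}j_{w_i}$. Charts at adjacent vertices are then at least $\eta$ apart. We may also assume that each $c'_u$ varies by less than $\eta/3$ over $\operatorname{St}(u)$. Therefore
$$c'_{u,(1-s)t+su},\qquad t\in\operatorname{St}(u),\quad 0\le s\le1,$$
is a deformation through markings. It is stationary on the boundary and ends in $X^{f,\delta}$. Marking both $(u,0)$ and $(u,1)$ in the prism by this family gives the required homotopy.

**Step 3: conclusion.** We now have a homotopy fibre sequence $K(f)\to|X|\to\mathcal L$, and $|X|\to\mathcal F$ is a weak equivalence. The fibre sequence of the composite $|X|\to\mathcal L\to\mathcal F$ gives
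$$K(f)\simeq\Omega\operatorname{hofib}_f(\mathcal L\to\mathcal F).$$

Base $|X|$ at a chart of $f$. For $k\ge1$, the group $\pi_k|X|$ injects into $\pi_k\mathcal L$ as a complement to $\ker(\pi_k\mathcal L\to\pi_k\mathcal F)$. The long exact sequence now gives the direct sum formula.

Since $\pi_0|X|\to\pi_0\mathcal L$ is injective, $\pi_1\mathcal L$ acts transitively on $\pi_0K(f)$, with stabilizer $\pi_1|X|$. The complementary kernel therefore acts freely and transitively. ∎

## 5. Proof of Theorem 2

Let $Y=S^*M$. Write $R(f)$ and $\Sigma(f)$ for the sets of simple regular points and simple cusp points. By stability and compactness of $\Lambda$, the condition $x\in R(f)\cup\Sigma(f)$ is open in $(f,x)$. The set $\Sigma(f)$ is a hypersurface with an upper and a lower side, and locally it varies continuously with $f$.

A *zigzag path* is a path in $\Lambda$ that leaves $\Sigma(f)$ transversally into the upper side, runs through $R(f)$, and arrives at $\Sigma(f)$ transversally from the lower side. It is required to be embedded, except that its endpoints may coincide.

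An embedding lies in $\mathcal Z$ exactly when it has a zigzag path. Nearby embeddings have nearby zigzag paths, so $\mathcal Z$ is open.

### From paths to blocks

A *zigzag ball* is a closed ball $N\subset M$ that, in suitable coordinates, is a large round ball in $\mathbb R^2\times\mathbb R^{n-1}$ over which $g$ is injective with image $N\cap(\zeta\times\mathbb R^{n-1})$. Diffeomorphisms of $M$ lift to contactomorphisms of $S^*M$. So $\pi^{-1}(N)$ is a block, and by §2 its interior contains a chart.

**Lemma 5.1.** *If $\gamma$ is a zigzag path, every neighbourhood $U$ of $g(\gamma)$ contains two disjoint zigzag balls.*

*Proof.* Modify $\gamma$ inside $g^{-1}(U)$ so that its endpoints are distinct. This is possible because $\dim\Sigma\ge1$. Arrange also that near each end it is a half-line $\{q=0\}$ in a cusp normal form. Since its points are simple, no other part of the front comes near $g(\gamma)$.

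Extend the normal-form coordinates $q$ at the two ends to a map $q$ from a neighbourhood of $g(\gamma)$ to $\mathbb R^{n-1}$, such that $q\circ g$ vanishes on $\gamma$ and is a submersion along it. To do so, extend the two normal framings along $\gamma$, reflecting a coordinate at one end if necessary. Then extend off the smooth part of the front.

Using a partition of unity, lift the coordinate fields of $\mathbb R^{n-1}$ to fields tangent to the front and equal to $\partial_{q_i}$ near the ends. Their flows identify a neighbourhood of $g(\gamma)$ with a product $D^2\times D^{n-1}$, in which the front is a curve times $D^{n-1}$.

Take $D^2$ to be a thin neighbourhood of $g(\gamma)$ in $q^{-1}(0)$. The curve is then an arc with two semicubical cusps and no crossings. Its middle branch is upper at one cusp and lower at the other, so it is diffeomorphic to the standard zigzag. Restricting to two disjoint discs in $D^{n-1}$ and rescaling gives the two balls. ∎

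### Averaging zigzags

When $n=2$, zigzag paths chosen at different parameters can cross essentially, so general position does not separate them. The following argument works for all $n\ge2$.

**Proposition 5.2.** *Let $f:P\to\mathcal Z$ be a family, let $x_0\in\Lambda$, and let $r\ge0$. There are pairwise disjoint, relatively compact open sets $U_0,\dots,U_r\subset P\times M$ such that*

- *every slice $U_{j,t}$ contains $g_t(\gamma)$ for some zigzag path $\gamma$ of $f_t$;*
- *their closures miss the graph of $t\mapsto g_t(x_0)$.*

*Proof.* Cut $R(f_t)\cup\Sigma(f_t)$ along $\Sigma(f_t)$. This gives a manifold $\widehat R_t$ with boundary $\partial_+\sqcup\partial_-$, the upper and lower copies of $\Sigma(f_t)$. Fix a Riemannian measure on $\Lambda$.

**Step 1: a divergence-free field.** Given $t_0$, take a zigzag path with distinct endpoints. Prolong it slightly and thicken it to a box $[-1,2]\times D^{n-1}$ with coordinates $(s,y)$. For $t$ near $t_0$, the box lies in $R(f_t)\cup\Sigma(f_t)$ and meets $\Sigma(f_t)$ in two graphs over $D^{n-1}$. The field $\partial_s$ crosses both from the lower side to the upper side.

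Write the measure as $\mu(s,y)\,ds\,dy$. Let $\beta\ge0$ be a nonzero bump function supported in $\operatorname{int}D^{n-1}$. The field
$$v=\beta(y)\,\mu(s,y)^{-1}\partial_s$$
is divergence-free. Restrict it to the region between the two graphs and extend it by zero. The result is smooth and compactly supported on $\widehat R_t$.

Combine finitely many such fields using a partition of unity on $P$, and call the result $V_t$. It is divergence-free and compactly supported. On $\partial_+$ it is zero or points strictly inward. On $\partial_-$ it is zero or points strictly outward. Its flux through $\partial_+$ is positive.

**Step 2: crossing trajectories exist.** A trajectory entering through $\partial_+$ either runs forever or exits transversally through $\partial_-$. Let $A\subset\partial_+$ be the set of entry points of those that run forever. Flowing $A$ for time $\tau$ sweeps out, injectively, a set of volume $\tau\cdot\operatorname{flux}(A)$. Since $\Lambda$ has finite volume, $\operatorname{flux}(A)=0$.

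Hence some trajectory crosses from $\partial_+$ to $\partial_-$. Its image in $\Lambda$ is a zigzag path, which we call a *crossing*.

Distinct trajectories in $\widehat R_t$ are disjoint. In $\Lambda$, distinct crossings can therefore meet only when one ends where the other starts. Thus a crossing meets at most three crossings, counting itself. At most two crossings contain $x_0$.

Locally on $\widehat R_t$, the field $V_t$ is a combination of fixed smooth fields with coefficients continuous in $t$. By transversality at its ends, a crossing persists continuously when $t$ and its entry point vary slightly. The entry point varies in dimension $n-1\ge1$. So each parameter has a compact neighbourhood carrying infinitely many continuous families of crossings that are distinct at every parameter.

**Step 3: disjoint choices.** Embed $P$ in some $\mathbb R^d$ and fix an integer $L>3^{d+1}(r+1)+2$. Choose finitely many neighbourhoods $P_i$ from Step 2 whose interiors cover $P$, and $L$ of the families over each. Let $\mathcal G$ be this finite collection, together with the constant family $\{x_0\}$.

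The set of parameters at which two given members of $\mathcal G$ meet is closed. Hence every $t$ has a neighbourhood $O_t$ such that two members meeting anywhere over $O_t$ are both defined at $t$ and meet there.

Cover $P$ by its intersections $Q$ with the closed cubes of a fine grid. Take the grid so fine that each $Q$ lies in some $O_t$ and in some $P_i$. Over $Q$, any family of crossings in $\mathcal G$ then meets at most three of the $L$ families belonging to $P_i$. At most two of them contain $x_0$ anywhere over $Q$.

For each $Q$ in turn, choose $r+1$ of these families, $\gamma_{Q,0},\dots,\gamma_{Q,r}$. Require each to miss, over $Q$, both $x_0$ and all earlier choices for $Q$ and its neighbouring cubes. There are at most $3^d(r+1)$ such earlier choices, so the bound on $L$ makes this possible.

All points of crossings are simple. Therefore the compact sets
$$\bigcup_Q\{(t,g_t(x)):t\in Q,\ x\in\gamma_{Q,j}(t)\},\qquad 0\le j\le r,$$
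are pairwise disjoint and miss the graph of $g_t(x_0)$. Take the $U_j$ to be small neighbourhoods of them. ∎

### Families with zigzag faces are loose

In $S^*M$, apply Proposition 5.2 with $r=\dim P$. By Lemma 5.1, the preimages $W_j$ of the $U_j$ show that the family is loose.

For a family in $\mathbb R^{2n+1}\subset S^*\mathbb R^{n+1}$, first construct the $W_j$ in the larger manifold. Let $B\subset\mathbb R^{2n+1}$ be a large closed ball containing the family. Choose a relatively compact open set $A\subset S^*\mathbb R^{n+1}$ containing $B$ and all the slices $W_{j,t}$.

We have $S^*\mathbb R^{n+1}\cong J^1S^n$. Fibrewise scaling and a neighbourhood of the Legendrian unknot therefore give a contact embedding $e:A\to\mathbb R^{2n+1}$. By the contact disc theorem [G, §2.6], $e|_B$ extends to a contactomorphism $\Psi$ of $\mathbb R^{2n+1}$. The embedding $\Psi^{-1}e$ fixes the family and carries the $W_j$ to the required sets in $\mathbb R^{2n+1}$.

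### The weak equivalence

We need a general position statement in order to insert new zigzags.

**Lemma 5.3.** *Let $f_t:\Lambda\to S^*M$, $t\in D^k$, be a smooth family of embeddings, Legendrian near distinct points $x_0,\dots,x_k$. After an arbitrarily small ambient contact isotopy, for every $t$ some $x_i$ is simple and regular.*

*Proof.* Suppose no $x_i$ is simple and regular at $t$. Group the $x_i$ according to the fibre of $\pi$ containing their image.

- A group of $m\ge2$ points imposes $(m-1)(n+1)\ge m$ conditions.
- A singleton that is not regular imposes at least one condition on its Legendrian tangent plane.
- Any other singleton shares its fibre with a further point of $\Lambda$. This imposes $n+1$ conditions and introduces $n$ parameters.

All the points involved are distinct. Contact vector fields act infinitesimally transitively on configurations of distinct points equipped with Legendrian planes, so the conditions are independent. Their net codimension is at least $k+1$. By parametric transversality, after a generic small contactomorphism none of the finitely many patterns occurs over $D^k$. ∎

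Call a block a *zigzag block* if its interior contains $\pi^{-1}(g(\gamma))$ for some zigzag path $\gamma$. This is an open condition, since the fibres of $\pi$ are compact. If a homotopy preserves a zigzag block and ends at a genuine embedding, then it ends in $\mathcal Z$.

Let $f:(D^k,\partial D^k)\to(\mathcal F,\mathcal Z)$ be given, with $k\ge0$. We may assume it is smooth. We deform it into $\mathcal Z$ rel boundary.

**Blocks over the boundary.** Apply Proposition 5.2 to the boundary family, with $r=k$. By Lemma 5.1, each $\pi^{-1}(U_{j,t})$ contains a zigzag block and a chart disjoint from it. By isotopy extension, both extend to nearby parameters with the same properties.

Triangulate $\partial D^k$ finely. For each simplex $\sigma$, let $P_\sigma$ be the closed star of its barycentre in the second barycentric subdivision. These sets cover $\partial D^k$, and those belonging to distinct simplices of equal dimension are disjoint. Over $P_\sigma$, choose a family of zigzag blocks $b_\sigma$ and a disjoint family of charts $a_\sigma$, both lying over $U_{\dim\sigma}$. All these families are pairwise disjoint wherever defined.

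Choose a disc $\Delta$ centred at $x_0$, so small that $g_t(\Delta)$ misses their projections to $M$. Apply Lemma 3.2, and extend $a_\sigma$ and $b_\sigma$ radially over $|t|\ge1/2$.

**Blocks over the interior.** Choose further distinct points $x_1,\dots,x_k\in\operatorname{int}\Delta$. Apply the isotopy of Lemma 5.3, cut off in the parameter so that it acts fully for $|t|\le3/4$ and trivially on $\partial D^k$. Carry $a_\sigma$ and $b_\sigma$ along. If the isotopy is small enough, the $b_\sigma$ remain zigzag blocks and all the projections still miss $g_t(\Delta)$.

The open sets
$$O_i=\{t\in\operatorname{int}D^k: x_i\text{ is simple and regular for }g_t\}$$
cover $\{|t|\le1/2\}$. Choose subcomplexes $Q_i\subset O_i$ of a fine subdivision that still cover this smaller disc. Choose cutoffs $\chi_i$ with compact support in $O_i$, equal to $1$ on $Q_i$.

For $t\in\operatorname{supp}\chi_i$, the normal exponential map of the front gives coordinates on a small ball about $g_t(x_i)$, continuous in $t$. Over this ball, $f_t$ is just the zero section of $J^1\mathbb R^n$. By compactness we can take the balls so small that, at each $t$, they miss one another and the projections of all $a_\sigma$ and $b_\sigma$.

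In the $i$-th ball, insert a small copy of $E_{s\chi_i(t)}$, $0\le s\le1$. This formal homotopy is stationary on $\partial D^k$ and preserves the boundary blocks and charts. Apply Lemma 5.1 once to the model $E_1$. Over each $Q_i$, this gives a family of zigzag blocks $b_i$ and a disjoint family of charts $a_i$.

**Filling.** The sets $P_\sigma\times[1/2,1]$ and $Q_i$ cover $D^k$, and their charts and blocks satisfy the hypotheses of Lemma 3.1. That lemma makes the family genuine rel boundary, while preserving at least one zigzag block at every parameter. The final family therefore lies in $\mathcal Z$.

Thus every map $(D^k,\partial D^k)\to(\mathcal F,\mathcal Z)$ deforms into $\mathcal Z$, and the inclusion is a weak homotopy equivalence. ∎
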